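\documentclass[12pt, leqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{stheorem}{Theorem}[section]
\newtheorem{scorollary}[stheorem]{Corollary}
\newtheorem{slemma}[stheorem]{Lemma}
\newtheorem{sproposition}[stheorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\GO}{GO}
\DeclareMathOperator{\PGO}{PGO}
\DeclareMathOperator{\Spin}{Spin}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\GG{\mathbb{G}}
\def\cO{\mathcal{O}}
\def\OO{\mathrm{O}}
\def\sm{\smallskip}

\title[Commutators and $R$-equivalence]{Commutators and $R$-equivalence \\ in reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


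\begin{document}

\begin{abstract}
We study whether the group $G(k)/R$ of $R$-equivalence classes of a reductive group $G$ over an arbitrary field $k$ is abelian. We prove that it is, whatever the radical and the isogeny type, when the simple factors of $G$ are of type $A$, $B$, $C$, $G_2$, non-trialitarian $D_{2m}$, or $D_{2m+1}$ with a rational outer automorphism. For every reductive group, the derived subgroup of $G(k)/R$ is killed by $30$. The remaining exceptional factors, including $E_8$, are allowed in the first statement if the absolute Galois group of $k$ has order prime to $15$. We give an application to weak approximation.
\end{abstract}

\maketitle

\section{Introduction}

The $R$-equivalence classes of rational points of a reductive group $G$ over a field $k$ form a group $G(k)/R$. It is an old question whether this group is always abelian, see \cite[\S 18.2]{Vo} and \cite[\S 7]{CT2022}. Scavia has shown that the answer is negative if one drops reductivity \cite{Sc}.

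The positive results in the literature come mostly from a computation of $G(k)/R$. Work of Platonov, Voskresenski\u{\i}, Yanchevski\u{\i}, Chernousov and Merkurjev identifies it for simply connected groups of type $A$ \cite{Vo, CM1998} and for spinor groups of quadratic forms \cite{CM2001}. Merkurjev computed it for adjoint classical groups \cite{Me1996}. Over several kinds of fields of small dimension, it is given by a flasque resolution \cite{CTGP, CT2008}. However, $G(k)/R$ changes under isogeny. Over a general field, these computations do not decide the question for a central product such as
$$
\bigl( \SU(B,\tau) \times \Spin(q) \times T \bigr)/\mu ,
$$
where $T$ is a torus and $\mu$ is a finite central subgroup.

Our aim is to treat such groups without computing $G(k)/R$. We work with the commutator morphism
$$
c : G^{ad} \times G^{ad} \to G^{sc}
$$
and show that, in many cases, its values at rational points are $R$-equivalent to $1$ in $G^{sc}$. This property can be checked on each simple factor separately. We obtain that $G(k)/R$ is abelian, in any characteristic, as soon as each absolutely simple factor of $G$ (or of its anisotropic kernel) is of one of the following kinds (Theorem \ref{thm_main}):

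\sm

(a) type $A_n$, $B_n$, $C_n$ or $G_2$;

\sm

(b) type $D_n$ with $n$ even, not trialitarian;

\sm

(c) type $D_n$ with $n$ odd, having a rational outer automorphism.

\sm

\noindent The groups attached to quadratic forms are all in this list.

The main tool is a construction on root systems which is equivariant for the Galois group. It shows that certain power maps of maximal tori factor through rational tori. It applies to all types, and shows that the derived subgroup of $G(k)/R$ is always killed by $30$. If the finite separable extensions of $k$ have degree prime to $15$, the factors of type $F_4$, $E_6$, $E_7$ and $E_8$ can be added to the list. The last section contains an application to weak approximation (Theorem \ref{thm_wa}).

We do not settle the question in full. Over a general field, our commutativity theorem leaves out the trialitarian factors, the types $F_4$, $E_6$, $E_7$, $E_8$, and the factors of type $D_n$, $n \geq 5$ odd, without a rational outer automorphism. When only factors of the last kind are added, we prove that $G(k)/R$ is nilpotent of class at most $2$.

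\bigskip

\noindent{\bf Conventions and notation.}
Reductive groups are connected. We write $k_s \subset \overline k$ for a separable and an algebraic closure of $k$, and $\Gamma_k=\Gal(k_s/k)$. The adjoint group of $G$ is $G^{ad}$, and $G^{sc}$ is the simply connected cover of its derived group. We have
\begin{equation}\label{eq_factors}
G^{sc}= \prod_i R_{k_i/k}(G_i),
\end{equation}
where $k_i/k$ is finite separable and $G_i$ is an absolutely almost simple simply connected $k_i$-group. We call the $G_i$ the \emph{factors} of $G$. The type $D_n$ is used for $n \geq 4$ only. We put $[x,y]=xyx^{-1}y^{-1}$. Our reference for classical groups is \cite{KMRT}.

\section{$R$-equivalence and the commutator morphism}

\subsection{Definition}
Let $\cO$ be the semilocal ring of $\mathbb A^1_k$ at $0$ and $1$. On the set of $k$-points of a variety $X$, $R$-equivalence is the equivalence relation generated by $x(0) \sim x(1)$ for $x \in X(\cO)$. It is respected by $k$-morphisms of varieties. If $X$ is open in an affine space, then any two $k$-points are equivalent, since they lie on a line.

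For a reductive $k$-group $G$, the class $RG(k)$ of $1$ is a subgroup which is stable under all $k$-automorphisms of $G$, and $G(k)/R=G(k)/RG(k)$. This construction commutes with products and with Weil restriction along finite separable extensions.

\begin{slemma}\label{lem_moving}
Assume that $k$ is infinite. Let $H$ and $G$ be reductive $k$-groups and let $f: H \to G$ be a morphism of $k$-varieties. The following are equivalent:

\sm

(i) $f(H(k)) \subset RG(k)$;

\sm

(ii) $f(T(k)) \subset RG(k)$ for every maximal $k$-torus $T$ of $H$;

\sm

(iii) $f(U(k)) \subset RG(k)$ for some non-empty open subset $U$ of $H$.
\end{slemma}

\begin{proof}
The implication $(i) \Longrightarrow (ii)$ is clear.

\sm

\noindent $(ii) \Longrightarrow (iii)$. Take for $U$ the set of regular semisimple elements. Each $h \in U(k)$ lies in the identity component of its centralizer, which is a maximal $k$-torus.

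\sm

\noindent $(iii) \Longrightarrow (i)$. The variety $H$ is unirational \cite[Theorem 18.2]{Bo}, so there is a dominant morphism $V \to H$ with $V$ open in an affine space. The image of $V(k)$ is Zariski dense and lies in a single class. By translation, every class is Zariski dense. Hence each $h \in H(k)$ is equivalent to some $u \in U(k)$, and $f(h) \sim f(u) \sim 1$.
\end{proof}

The next fact is well known.

\begin{slemma}\label{lem_levi}
Let $M$ be a Levi subgroup of a parabolic $k$-subgroup $P$ of a reductive $k$-group $G$. Then $M(k)/R \to G(k)/R$ is onto.
\end{slemma}

\begin{proof}
Let $U$ and $U^-$ be the unipotent radicals of $P$ and of the opposite parabolic subgroup containing $M$. We have $G(k)=U(k)\,U^-(k)\,U(k)\,M(k)$ by \cite[Exp.\ XXVI, Corollaire 5.2]{SGA3}. The varieties $U$ and $U^-$ are affine spaces, so their $k$-points lie in $RG(k)$.
\end{proof}

\subsection{Commutators and powers}
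Let $G$ be a semisimple simply connected $k$-group with scheme-theoretic center $Z$. The commutator map of $G$ is invariant under translation by $Z \times Z$. By faithfully flat descent, it factors through a morphism
$$
c: G^{ad} \times G^{ad} \to G .
$$
In the same way, if an integer $m$ kills $Z$, the map $x \mapsto x^m$ factors through a morphism of varieties
$$
\pi_m : G^{ad} \to G .
$$
We say that $G$ has \emph{property} (C) if $c(g,h) \in RG(k)$ for all $g,h \in G^{ad}(k)$. The class of $c(g,h)$ depends only on the classes of $g$ and $h$ in $G^{ad}(k)/R$.

\begin{slemma}\label{lem_criteria}
Each of the following conditions implies property {\rm (C)}:

\sm

(i) $G(k)/R=1$;

\sm

(ii) $G^{ad}(k)/R=1$;

\sm

(iii) $Z$ is killed by $2$ and $\pi_2(G^{ad}(k)) \subset RG(k)$.
\end{slemma}

\begin{proof}
Case (i) is obvious, and (ii) follows from $c(1,1)=1$. For (iii), the identity $(xy)^2=x^2\,[x^{-1},y]\,y^2$ in $G$ descends to
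$$
\pi_2(gh)= \pi_2(g)\; c(g^{-1},h)\; \pi_2(h).
$$
Thus $c(g^{-1},h)$ belongs to $RG(k)$.
\end{proof}

\begin{slemma}\label{lem_reduction}
Let $G$ be a reductive $k$-group with factors $G_i$, and let $I$ be the set of indices $i$ such that $G_i$ does not have property {\rm (C)}. Then the derived subgroup of $G(k)/R$ is contained in the image of the homomorphism
$$
\prod_{i \in I} G_i(k_i)/R \longrightarrow G(k)/R .
$$
\end{slemma}

\begin{proof}
Let $g,h \in G(k)$ have images $(g_i)$ and $(h_i)$ in $G^{ad}(k)=\prod_i G_i^{ad}(k_i)$. Over $\overline k$, each of $g$, $h$ is the product of a central element and of an element coming from $G^{sc}$. Therefore $[g,h]$ is the image of $\bigl(c(g_i,h_i)\bigr)_i \in G^{sc}(k)$. The components with $i \notin I$ are $R$-equivalent to $1$.
\end{proof}

\section{Power maps}

In this section and the next one, $k$ is infinite and $G$ is an absolutely almost simple simply connected $k$-group of rank $r$, with center $Z$.

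\subsection{Some rational tori}
A \emph{signed basis} of a $\Gamma_k$-lattice is a basis $(e_j)$ such that the set $\{\pm e_j\}$ is stable under $\Gamma_k$. The dual of a signed basis is again one.

\begin{slemma}\label{lem_signed}
Let $S$ be a $k$-torus whose character lattice has a signed basis. Then $S(k)/R=1$.
\end{slemma}

\begin{proof}
Let $E$ be the \'etale $k$-algebra attached to the $\Gamma_k$-set $\{\pm e_j\}$. Multiplication by $-1$ defines an involution $x \mapsto \overline x$ of $E$, and $E$ is a quadratic \'etale algebra over the fixed subalgebra. The torus $S$ is defined in $R_{E/k}(\GG_m)$ by the equation $x \overline x=1$. By Hilbert's Theorem 90, the morphism $R_{E/k}(\GG_m) \to S$, $y \mapsto y/\overline y$, is onto on $k$-points. Its source is open in an affine space.
\end{proof}

\subsection{The equivariant construction}
Let $T$ be a maximal $k$-torus of $G$ and put $T^{ad}=T/Z$. Let $\Phi$ be the root system of $T$ over $k_s$, with Weyl group $W$, root lattice $Q$ and weight lattice $P$. The cocharacter lattices of $T$ and $T^{ad}$ are the coroot lattice $Q^\vee$ and the coweight lattice $P^\vee$. The group $\Gamma_k$ acts on these lattices through $\Aut(\Phi)$.

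An integer $m$ kills $Z$ if and only if $mP^\vee \subset Q^\vee$. In that case $\pi_m$ restricts to the homomorphism $T^{ad} \to T$ given by $m: P^\vee \to Q^\vee$. These homomorphisms are additive in $m$, so
$$
J(T)= \bigl\{ m \in \ZZ \ \mid \ mP^\vee \subset Q^\vee \ \text{ and } \ \pi_m(T^{ad}(k)) \subset RT(k) \bigr\}
$$
is an ideal of $\ZZ$.

\begin{sproposition}\label{prop_orbit}
Let $\Omega$ be a finite subset of $Q \times Q^\vee$, not containing $(0,0)$, which is stable under $W$, under $\Gamma_k$ and under multiplication by $-1$. Then the number
$$
m_\Omega= \frac{1}{2r} \sum_{(\chi,\lambda) \in \Omega} \langle \chi, \lambda \rangle
$$
belongs to $J(T)$.
\end{sproposition}

\begin{proof}
Let $\Lambda$ be the lattice with generators $[\omega]$, $\omega \in \Omega$, and relations $[-\omega]=-[\omega]$. A set $\Omega^+$ of representatives for $\Omega/\{\pm 1\}$ gives a signed basis of $\Lambda$. We define
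$$
u: P^\vee \to \Lambda, \quad x \mapsto \sum_{\omega=(\chi,\lambda) \in \Omega^+} \langle \chi, x \rangle \, [\omega],
$$
and
$$
v: \Lambda \to Q^\vee, \quad [(\chi,\lambda)] \mapsto \lambda .
$$
Each term of the sum is unchanged when $\omega$ is replaced by $-\omega$. So $u$ does not depend on $\Omega^+$, and both maps are equivariant for $W$ and for $\Gamma_k$.

The representation of $W$ on $P^\vee \otimes \QQ$ is absolutely irreducible, hence $v \circ u$ is a scalar. Its trace is $\sum_{\Omega^+} \langle \chi,\lambda \rangle$, so this scalar is $m_\Omega$. In particular $m_\Omega$ is an integer and $m_\Omega P^\vee \subset Q^\vee$. If $S$ is the $k$-torus with cocharacter lattice $\Lambda$, we have factored $\pi_{m_\Omega}$ as
$$
T^{ad} \to S \to T .
$$
We conclude by Lemma \ref{lem_signed}.
\end{proof}

\begin{stheorem}\label{thm_power}
Let $m$ be the Coxeter number of $G$ or, for the types listed below, the following integer:
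$$
\begin{array}{l|c}
\text{type} & m \\ \hline
D_n, \ n \text{ even, not trialitarian} & 2 \\
\text{trialitarian } D_4, \ F_4, \ E_6, \ E_7 & 6 \\
E_8 & 30
\end{array}
$$
Then $m \in J(T)$ for every maximal $k$-torus $T$ of $G$, and $\pi_m(G^{ad}(k)) \subset RG(k)$. In particular $G(k)/R$ and $G^{ad}(k)/R$ are killed by $m$.
\end{stheorem}

\begin{proof}
By Lemma \ref{lem_numbers}, $m$ is a greatest common divisor of numbers $m_\Omega$ as in Proposition \ref{prop_orbit}. Hence $m \in J(T)$. The second assertion follows from Lemma \ref{lem_moving} applied to $\pi_m$. For the last one, note that both composites of $\pi_m$ with $G \to G^{ad}$ are $m$-th power maps.
\end{proof}

\section{Property (C) for simple groups}

\subsection{The easy types}

\begin{sproposition}\label{prop_easy}
Property {\rm (C)} holds if $G$ is of inner type $A_n$, of type $B_n$, $C_n$ or $G_2$, or of non-trialitarian type $D_n$ with $n$ even.
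\end{sproposition}

\begin{proof}
If $G=\SL_1(A)$, then $A^\times \to G^{ad}(k)$ is onto, so $G^{ad}(k)/R=1$.

In type $B_n$, the short roots provide a signed basis of the character lattice of any maximal torus of $G^{ad}$. Lemmas \ref{lem_signed} and \ref{lem_moving} give $G^{ad}(k)/R=1$. In type $C_n$, the short coroots provide a signed basis of $Q^\vee$, and we get $G(k)/R=1$ in the same way. In type $G_2$, the maximal tori have dimension $2$ and are therefore rational \cite[\S 4.9]{Vo}. Their $R$-equivalence is trivial by Lemma \ref{lem_moving}, and again $G(k)/R=1$. In these cases Lemma \ref{lem_criteria}.(i) or (ii) applies.

In type $D_n$ with $n$ even, we use Theorem \ref{thm_power} and Lemma \ref{lem_criteria}.(iii).
\end{proof}

\subsection{The unitary case}
Here squares need not be $R$-equivalent to $1$. We show instead that squaring is multiplicative up to $R$-equivalence, by extending it to an open subset of an affine space. The extension attaches to an element $x$ a unitary element of reduced norm $\Nrd(x)/\overline{\Nrd(x)}$. The existence of such elements goes back to Merkurjev's work on the norm principle \cite{Me1995}.

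\begin{sproposition}\label{prop_unitary}
Property {\rm (C)} holds if $G$ is of outer type $A_n$.
\end{sproposition}

\begin{proof}
We have $G=\SU(B,\tau)$, where $B$ is a central simple algebra over a separable quadratic extension $L/k$ and $\tau$ is a unitary involution \cite[Theorem 26.9]{KMRT}. We write $a \mapsto \overline a$ for the conjugation of $L/k$. Let $\GU$ be the reductive $k$-group of similitudes of $(B,\tau)$, with multiplier $\mu(g)=\tau(g)g$. Its center is $R_{L/k}(\GG_m)$, so $\GU(k) \to G^{ad}(k)$ is onto. We have to show that $[g,h] \in RG(k)$ for all $g,h \in \GU(k)$.

We view $B$ as an affine space over $k$. For $x \in B$, consider the endomorphism
$$
\ell_x : s \mapsto s\,x + \tau(x)\, s
$$
of the $k$-vector space $\Sym(B,\tau)$ of symmetric elements. Let $U \subset B$ be the open subvariety on which $x$ is invertible, $\ell_x$ is bijective and $s(x)=\ell_x^{-1}(1)$ is invertible.

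For a point $x$ of $U$, the element $y=s(x)\,x$ is invertible and satisfies $y+\tau(y)=1$. Therefore $y$ commutes with $\tau(y)$, and
$$
w(x)= y \, \tau(y)^{-1}
$$
is unitary. Since $\Nrd(s(x))$ is invariant under conjugation, we have
$$
\Nrd(w(x))= \Nrd(x) / \overline{\Nrd(x)} .
$$
The right-hand side is multiplicative in $x$. We thus get a morphism
$$
f: V \to G, \qquad f(x,x')= w(xx')^{-1}\, w(x)\, w(x'),
$$
where $V$ is the open subvariety of $B \times B$ on which $x$, $x'$ and $xx'$ lie in $U$.

Since $k$ is infinite, there is $\theta \in L^\times$ such that $\theta$ and $\theta^2$ have non-zero trace. The maps $\ell_\theta$ and $\ell_{\theta^2}$ are the multiplications by these traces. Hence $(\theta,\theta) \in V(k)$ and $f(\theta,\theta)=1$. As $V$ is open in an affine space, it follows that $f(V(k)) \subset RG(k)$.

Let $U'$ be the open subset of $\GU$ consisting of the $g \in U$ such that $g+\tau(g)$ is invertible. For $g \in U'(k)$, the element $\tau(g)=\mu(g)g^{-1}$ commutes with $g$. Hence $s(g)=(g+\tau(g))^{-1}$ and
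$$
w(g)= g\,\tau(g)^{-1}= \mu(g)^{-1} g^2 .
$$
If $g$, $h$ and $gh$ lie in $U'(k)$, we obtain
$$
f(g,h)= (gh)^{-2} g^2 h^2 = h^{-1}\, [g^{-1},h^{-1}]\, h ,
$$
so that $[g^{-1},h^{-1}] \in RG(k)$. The conditions on $(g,h)$ define an open subset of $\GU \times \GU$ which contains $(\theta,\theta)$. By Lemma \ref{lem_moving}, the conclusion holds for all $g,h \in \GU(k)$.
\end{proof}

\subsection{The type $D_n$ with $n$ odd}
Let $n \geq 5$ be odd. Then $G=\Spin(A,\sigma,f)$ for a central simple $k$-algebra $A$ of degree $2n$ with a quadratic pair $(\sigma,f)$, and $\Aut(G)=\PGO(A,\sigma,f)$ \cite[Theorem 26.15]{KMRT}. We drop $(A,\sigma,f)$ from the notation. Let $\rho: G \to \OO^+$ be the vector representation, with kernel $\mu_2$, and let $\mu:\GO \to \GG_m$ be the multiplier. The map $\GO(k) \to \Aut(G)(k)$ is onto. Proper similitudes give the elements of $G^{ad}(k)$, and improper ones give the outer automorphisms.

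\begin{slemma}\label{lem_odd}
We have $\OO^+(k)/R=1$. The group $G(k)/R$ is killed by $2$, and $G^{ad}(k)$ acts trivially on it.
\end{slemma}

\begin{proof}
The weights of the vector representation provide a signed basis of the character lattice of any maximal torus of $\OO^+$. So the first assertion follows from Lemmas \ref{lem_signed} and \ref{lem_moving}. Let $h \in G^{ad}(k)$. The two morphisms $G \to G$ given by $x \mapsto x^2$ and $x \mapsto x \cdot ({}^h x)^{-1}$ factor through $\OO^+$ and fix $1$. They therefore map $G(k)$ into $RG(k)$.
\end{proof}

\begin{sproposition}\label{prop_odd}
Property {\rm (C)} holds if $G$ is of type $D_n$ with $n$ odd and has an outer $k$-automorphism. This is the case if $G$ is the spinor group of a quadratic form.
\end{sproposition}

\begin{proof}
For a quadratic form, a reflection induces an outer automorphism. We now prove the first assertion. The subgroup $N=\rho(RG(k))$ is normal in $\GO(k)$ and Zariski dense in $\OO^+$. We claim that
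\begin{equation}\label{eq_improper}
\gamma^2 \in \mu(\gamma)\, N \qquad \text{for every improper } \gamma \in \GO(k).
\end{equation}

We put $a=\mu(\gamma)$. Replacing $\gamma$ by $\gamma u$ with $u \in N$ changes neither $a$ nor the coset $\gamma^2N$. The condition that $a$ be a root of multiplicity at most $2$ of the reduced characteristic polynomial of $\gamma^2$ is open on the coset $\gamma\,\OO^+$. It is satisfied over $\overline k$ by $\sqrt a$ times the orthogonal sum of a reflection of a hyperbolic plane and of a general diagonal isometry of its complement. We may thus assume that $\gamma$ satisfies it.

Over $k_s$, the triple $(A,\sigma,f)$ comes from a quadratic space $(V,q)$. Write $V=V_1 \oplus V_2$, where $\gamma^2-a$ is nilpotent on $V_1$ and bijective on $V_2$. The corresponding idempotents lie in $k[\gamma^2] \subset A$, and $\dim V_1 \leq 2$.

We examine this decomposition over $\overline k$, using the isometry $\gamma_0=\gamma/\sqrt a$. Its generalized eigenspaces $V(\lambda)$ and $V(\lambda')$ are orthogonal unless $\lambda\lambda'=1$. Hence $V_1$ and $V_2$ are orthogonal and non-degenerate. For $\lambda \neq \pm 1$, the polar form vanishes on $V(\lambda)$, and so does $q$. Indeed, in characteristic $2$ the restriction of $q$ to $V(\lambda)$ is the square of a $\gamma_0$-invariant linear form, which is zero because $\gamma_0-1$ is bijective there.

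Choose one $\lambda$ in each pair $\{\lambda,\lambda^{-1}\}$ with $\lambda \neq \pm1$. The sum of the corresponding $V(\lambda)$ is a totally singular subspace of $V_2$ of half dimension, and it is stable under $\gamma_0$. So $\dim V_2$ is even and $\gamma_0$ is proper on $V_2$. It follows that $V_1$ is a plane on which $\gamma_0$ is improper. An improper isometry of a plane is a reflection, so $\gamma^2=a$ on $V_1$.

The subgroups $\Spin(V_1)$ and $\Spin(V_2)$ of $G_{k_s}$ are $\Gamma_k$-stable, and descend to $k$-subgroups $H_1$ and $H_2$ of $G$. The group $H_2$ is of type $D_{n-1}$ with $n-1$ even. It is not trialitarian, since the class of its representation $V_2$ is $\Gamma_k$-stable. As $\gamma$ is proper on $V_2$, it induces an element $\gamma_2 \in H_2^{ad}(k)$. Let $x \in H_2(\overline k)$ be a lift of the restriction of $\gamma_0$ to $V_2$. Then $\pi_2(\gamma_2)=x^2$, and $\rho(x^2)$ is the identity on $V_1$ and $\gamma_0^2$ on $V_2$. Thus
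$$
\rho\bigl(\pi_2(\gamma_2)\bigr)= a^{-1}\gamma^2 .
$$
Theorem \ref{thm_power} gives $\pi_2(\gamma_2) \in RH_2(k) \subset RG(k)$, and \eqref{eq_improper} is proved.

By assumption there is an improper $\gamma \in \GO(k)$. Let $g \in \GO(k)$ be proper. Applying \eqref{eq_improper} to $\gamma$ and to $\gamma g$, we find
$$
\gamma^{-1} g\, \gamma = \mu(g)\, g^{-1} \qquad \text{in } \GO(k)/N .
$$
The left-hand side is multiplicative in $g$, and $\mu(g)$ is central and multiplicative. So $g \mapsto g^{-1}$ is multiplicative modulo $N$. In other words, $[g,h] \in N$ for all proper $g,h \in \GO(k)$.

The values of $c$ at $k$-points therefore lie in $\mu_2(k)\cdot RG(k)$. Finally, $\mu_2$ is contained in the one-dimensional torus $H_1$, so $\mu_2(k) \subset RG(k)$ by Lemma \ref{lem_signed}.
\end{proof}

\subsection{The exceptional types}

\begin{sproposition}\label{prop_exceptional}
Let $G$ be of type $F_4$, $E_6$, $E_7$ or $E_8$. Assume that the degree of every finite separable extension of $k$ is prime to $3$, and also to $5$ in type $E_8$. Then $G$ has property {\rm (C)}.
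\end{sproposition}

\begin{proof}
Let $T$ be a maximal $k$-torus of $G$, let $k'/k$ be its splitting field and put $d=[k':k]$. For $t \in T(k)$, the element $t^d$ is the norm of a $k$-point of $R_{k'/k}(T_{k'})$, which is open in an affine space. Hence $d$ kills $T(k)/R$, and likewise $T^{ad}(k)/R$. If $e$ is the exponent of $Z$, it follows that $de \in J(T)$. Theorem \ref{thm_power} gives $6 \in J(T)$, or $30 \in J(T)$ in type $E_8$.

In types $F_4$, $E_7$ and $E_8$ we have $e \leq 2$, and the assumption on $d$ yields $2 \in J(T)$. Lemmas \ref{lem_moving} and \ref{lem_criteria}.(iii) give the result.

In type $E_6$, the group $T(k)/R$ is killed by $6$ and by $d$, hence by $2$. By Lemma \ref{lem_moving}, $G(k)/R$ is killed by $2$, so it is abelian. Next, every class in $T^{ad}(k)/R$ is a cube because $d$ is prime to $3$, and $t^3$ is the image of $\pi_3(t) \in T(k)$. Since every class in $G^{ad}(k)/R$ contains a regular semisimple element, the map $G(k)/R \to G^{ad}(k)/R$ is onto. So each $c(g,h)$ is $R$-equivalent to a commutator of two elements of $G(k)$, hence to $1$.
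\end{proof}

\section{Application to reductive groups}

\subsection{Commutativity}
The field $k$ is arbitrary again. We call a factor \emph{admissible} if it is of one of the kinds (a), (b), (c) of the Introduction, over its field of definition. If that field is infinite, an admissible factor has property (C), by Propositions \ref{prop_easy}, \ref{prop_unitary} and \ref{prop_odd}.

\begin{stheorem}\label{thm_main}
Let $G$ be a reductive group over a field $k$. Let $M$ be a Levi subgroup of a parabolic $k$-subgroup of $G$, for instance $G$ itself or the centralizer of a maximal split torus.

\sm

\noindent (1) If all factors of $M$ are admissible, then $G(k)/R$ is abelian.

\sm

\noindent (2) If each factor of $M$ is admissible or of type $D_n$ with $n$ odd, then the derived subgroup of $G(k)/R$ is central and killed by $2$.

\sm

\noindent (3) In all cases, the derived subgroup of $G(k)/R$ is killed by $30$. It is killed by $6$ if $M$ has no factor of type $E_8$.

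\sm

\noindent (4) Assume that every finite separable extension of $k$ has degree prime to $15$. Then the conclusion of (2) holds for every $G$. Moreover $G(k)/R$ is abelian provided that each factor of $M$ of type $D_n$, $n$ odd, has a rational outer automorphism.
\end{stheorem}

\begin{proof}
If $k$ is finite, then $G$ has a Borel subgroup, and $G(k)/R$ is abelian by Lemma \ref{lem_levi}. Let $k$ be infinite. All the conclusions pass to quotient groups, so by Lemma \ref{lem_levi} we may assume that $G=M$.

Let $I$ be as in Lemma \ref{lem_reduction}. The derived subgroup of $G(k)/R$ lies in the image of $\prod_{i \in I} G_i(k_i)/R$.

\sm

\noindent (1) The set $I$ is empty.

\sm

\noindent (2) Each $G_i$ with $i \in I$ is of type $D_n$ with $n$ odd. The group $G(k)$ acts on $G_i(k_i)$ through $G_i^{ad}(k_i)$. By Lemma \ref{lem_odd}, the above image is central and killed by $2$.

\sm

\noindent (3) For $i \in I$, the factor $G_i$ is of type $D_n$ with $n$ odd, or trialitarian, or of type $F_4$, $E_6$, $E_7$ or $E_8$. By Lemma \ref{lem_odd} and Theorem \ref{thm_power}, the group $G_i(k_i)/R$ is killed by $30$ in type $E_8$, and by $6$ otherwise.

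\sm

\noindent (4) The fields $k_i$ inherit the assumption. They have no separable cubic extension, so no factor is trialitarian. By Proposition \ref{prop_exceptional}, each $G_i$ with $i \in I$ is then of type $D_n$, $n$ odd, without a rational outer automorphism. We conclude as in (1) and (2).
\end{proof}

For the two extreme isogeny types, the condition in type $D_n$ can be dropped.

\begin{scorollary}
Assume that every finite separable extension of $k$ has degree prime to $15$. Then $G(k)/R$ is abelian for every semisimple $k$-group $G$ which is simply connected or adjoint.
\end{scorollary}

\begin{proof}
The field $k$ is infinite. By \eqref{eq_factors} and Theorem \ref{thm_main}.(4), we may assume that $G$ is absolutely almost simple of type $D_n$ with $n$ odd. In the simply connected case, $G(k)/R$ is killed by $2$ (Lemma \ref{lem_odd}). In the adjoint case, a commutator $[g,h]$ is the image of $\rho(c(g,h)) \in \OO^+(k)$, and $\OO^+(k)/R=1$.
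\end{proof}

\subsection{Weak approximation}
Let $\Sigma$ be a non-empty finite set of pairwise inequivalent valuations of rank one of $k$, and put $G_\Sigma=\prod_{v \in \Sigma} G(k_v)$. Over a number field, Sansuc showed that the closure of $G(k)$ in $G_\Sigma$ is a normal subgroup with finite abelian quotient \cite[\S 3]{San}. We obtain normality and commutativity over any field, for groups with admissible factors.

We use the following theorem of Sawant \cite[Theorem 3]{Saw}. Let $H$ be an absolutely almost simple simply connected group over an infinite field $K$, and let $S$ be a finite set of pairwise independent non-trivial valuations of $K$. Then $RH(K)$ is dense in $\prod_{w \in S} RH(K_w)$.

\begin{stheorem}\label{thm_wa}
Let $G$ be a reductive $k$-group whose factors are admissible. Then the closure of $G(k)$ in $G_\Sigma$ is a normal subgroup, and the quotient is abelian.
\end{stheorem}

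\begin{proof}
The closure is a subgroup, so it is enough to show that it contains all commutators. Let $\Sigma_i$ be the set of valuations of $k_i$ lying over $\Sigma$. They are pairwise independent, and
$$
\prod_{v \in \Sigma} G^{sc}(k_v)= \prod_i \prod_{w \in \Sigma_i} G_i(k_{i,w}) .
$$
Admissibility is preserved by field extensions, so $G_i$ has property (C) over each $k_{i,w}$. As in the proof of Lemma \ref{lem_reduction}, a commutator in $G_\Sigma$ is then the image of an element of $\prod_i \prod_w RG_i(k_{i,w})$. By Sawant's theorem, this element lies in the closure of $G^{sc}(k)=\prod_i G_i(k_i)$. Its image therefore lies in the closure of $G(k)$.
\end{proof}

\appendix

\section{Computations in root systems}

We keep the notation of Proposition \ref{prop_orbit}. The numerical data are taken from the tables of \cite{Bki}.

\begin{slemma}\label{lem_numbers}
The following numbers are of the form $m_\Omega$:

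\sm

(i) the Coxeter number, in every type;

\sm

(ii) $6$ in type $F_4$;

\sm

(iii) $4$ in non-trialitarian type $D_n$, $54$ in type $E_6$, and $24$ in type $E_7$.

\sm

\noindent Consequently each integer $m$ in Theorem \ref{thm_power} is a greatest common divisor of such numbers.
\end{slemma}

\begin{proof}
(i) For $\Omega=\{(\alpha,\alpha^\vee) \mid \alpha \in \Phi\}$, we get $m_\Omega=|\Phi|/r$, which is the Coxeter number.

\sm

\noindent (ii) We keep only the $24$ long roots, and get $24/4=6$.

\sm

\noindent (iii) We identify $Q^\vee$ with $Q$ by the invariant form for which roots have square length $2$. Let $X \subset P$ be a finite set of non-zero weights which is stable under $W$, $\Gamma_k$ and $-1$. Assume that its elements have square length $l$ and that $eX \subset Q$. For $\Omega=\{(e\chi,e\chi) \mid \chi \in X\}$, we have
$$
m_\Omega= \frac{e^2\, l\, |X|}{2r}.
$$

In type $D_n$, we take the weights of the vector representation. For $n=4$ we choose one of the three $8$-dimensional representations whose class is $\Gamma_k$-stable, which is possible since $G$ is not trialitarian. In types $E_6$ and $E_7$, we take all the weights of the minuscule representations. The values are as follows:
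$$
\begin{array}{c|c|c|c|c}
\text{type} & |X| & l & e & m_\Omega \\ \hline
D_n & 2n & 1 & 2 & 4 \\
E_6 & 54 & 4/3 & 3 & 54 \\
E_7 & 56 & 3/2 & 2 & 24
\end{array}
$$

Finally, the Coxeter numbers of $D_n$, $E_6$, $E_7$ and $E_8$ are $2n-2$, $12$, $18$ and $30$. This gives $6$ for $D_4$ and $30$ for $E_8$. We have $\gcd(2n-2,4)=2$ for $n$ even, and $\gcd(12,54)=\gcd(18,24)=6$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo} A. Borel, {\it Linear algebraic groups}, second edition, Graduate Texts in Mathematics 126, Springer, 1991.

\bibitem{Bki} N. Bourbaki, {\it Groupes et alg\`ebres de Lie}, Chapitres 4, 5 et 6, Hermann, 1968.

\bibitem{CM1998} V. Chernousov and A. Merkurjev, {\it $R$-equivalence and special unitary groups}, J. Algebra {\bf 209} (1998), 175--198.

\bibitem{CM2001} V. Chernousov and A. Merkurjev, {\it $R$-equivalence in spinor groups}, J. Amer. Math. Soc. {\bf 14} (2001), 509--534.

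\bibitem{CT2008} J.-L. Colliot-Th\'el\`ene, {\it R\'esolutions flasques des groupes lin\'eaires connexes}, J. reine angew. Math. {\bf 618} (2008), 77--133.

\bibitem{CT2022} J.-L. Colliot-Th\'el\`ene, {\it Une liste de probl\`emes}, arXiv:2212.05791.

\bibitem{CTGP} J.-L. Colliot-Th\'el\`ene, P. Gille and R. Parimala, {\it Arithmetic of linear algebraic groups over two-dimensional geometric fields}, Duke Math. J. {\bf 121} (2004), 285--341.

\bibitem{SGA3} M. Demazure and A. Grothendieck, {\it Sch\'emas en groupes (SGA 3)}, Lecture Notes in Mathematics 151--153, Springer, 1970.

\bibitem{KMRT} M.-A. Knus, A. Merkurjev, M. Rost and J.-P. Tignol, {\it The book of involutions}, Colloquium Publications 44, Amer. Math. Soc., 1998.

\bibitem{Me1995} A. Merkurjev, {\it The norm principle for algebraic groups}, St. Petersburg Math. J. {\bf 7} (1996), 243--264.

\bibitem{Me1996} A. Merkurjev, {\it $R$-equivalence and rationality problem for semisimple adjoint classical algebraic groups}, Publ. Math. IH\'ES {\bf 84} (1996), 189--213.

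\bibitem{San} J.-J. Sansuc, {\it Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres}, J. reine angew. Math. {\bf 327} (1981), 12--80.

\bibitem{Saw} A. Sawant, {\it Retract rationality, $R$-equivalence and weak approximation in semisimple simply connected groups}, arXiv:2612.19010.

\bibitem{Sc} F. Scavia, {\it Pathologies du groupe des classes de $R$-\'equivalence d'un groupe alg\'ebrique lin\'eaire}, arXiv:2112.13604.

\bibitem{Vo} V. E. Voskresenski\u{\i}, {\it Algebraic groups and their birational invariants}, Translations of Mathematical Monographs 179, Amer. Math. Soc., 1998.

\end{thebibliography}

\end{document}
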